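\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\laz}{{\mathbb L}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\ffi}{\varphi}
\newcommand{\row}{\rightarrow}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title{The chain lemma for all primes and norm varieties for sums of two symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
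We extend three basic properties of Pfister forms to pure symbols of any degree in Milnor's K-theory
modulo any prime $p$. Over a $p$-special field of characteristic zero, two presentations of the same
symbol are connected by a bounded chain of elementary moves, and if one symbol divides another, then
the quotient can be chosen to be a symbol. Every sum of two symbols of degree $n$ has a norm variety of
dimension $(n-1)(p^n-1)$, and this dimension is the least possible for the generic sum. Rost's chain
lemma puts one slot of a symbol in a prescribed position. Here all the slots are controlled at once,
with the help of the Dickson invariants of $SL_n(\ff_p)$ and of the degree formula in Algebraic Cobordism.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{Intro}

Pure symbols generate Milnor's K-theory, and much of what is known about $K^M_*/2$ rests on the
fact that a symbol modulo $2$ is the same thing as a Pfister form. Three properties of these forms are in constant
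use. Two presentations of one form are connected by a chain of elementary moves (the chain
P-equivalence theorem of R.Elman and T.Y.Lam \cite{EL}). If one Pfister form divides another, the
quotient can be chosen to be a Pfister form. And the equality of two symbols is detected by an algebraic
variety, the variety of isometries.

For odd $p$ there are no such forms. Their place is taken by the {\it norm varieties} of M.Rost
(\cite{Ro02}, \cite{SJ}, \cite{HW}), which are controlled by the $p$-primary divisibility of
characteristic numbers. On the side of cobordism the odd primes are now on a par with $p=2$:
A.Vishik \cite{Vi16} constructed Symmetric operations for all primes, which encode this divisibility
and contain the invariant of Rost's degree formula. On the side of symbols much less is known.
The chain lemma of Rost says that, up to an extension of degree prime to $p$, a symbol which is split
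by $F(\sqrt[p]{t})$ has a presentation with $t$ as a slot. For $n=2$ this is enough to connect any two
presentations. For $n>2$ it does not allow one to prescribe a second slot while keeping the first.
Accordingly, the list of classes known to have norm varieties given in \cite{Vi25} contains
sums of two symbols of arbitrary degree only for $p=2$.

In this article we prove all three properties for all primes and all degrees $n\geq 2$, in characteristic zero.
\begin{itemize}
\item Over a $p$-special field, $\{a_1,\ldots,a_n\}=\{b_1,\ldots,b_n\}$ modulo $p$ if and only if
the two tuples are connected by moves which multiply one slot by a norm from the Kummer algebra of another.
The number of moves is bounded in terms of $n$ and $p$ -- see Theorem \ref{chain}.
\item Over a $p$-special field, a symbol of degree $n$ divisible by $\{t_1,\ldots,t_k\}$, $k<n$, can be written as
$\{t_1,\ldots,t_k,c_{k+1},\ldots,c_n\}$ -- see Theorem \ref{factor}. The case $k=1$ is that of Rost.
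\item A sum of two symbols of degree $n$ with $k$ common slots has a norm variety of dimension
$(n-k-1)p^n+p^k-(n-k)$, and in the generic case it has no smaller one -- see Theorems \ref{norm} and \ref{cdim}.
\end{itemize}

Chains of moves are parametrized by towers of projective bundles of Kummer algebras, which we study
through the fixed points of a finite group. Both ideas are due to Rost, as is the use of special
correspondences \cite{Ro06}. We show that such towers behave like Bott--Samelson varieties
for the ``Weyl group'' $SL_n(\ff_p)$, and that the associated divided difference operators generate the
operator of the lowest possible degree (Theorem \ref{words}). The ideal used to prove this is the ideal of generalized invariants of V.Kac and
D.Peterson \cite{KP}. An equality of two symbols produces $n$ algebraic cycles on a covering of the tower, and the product of their
$(p-1)$-st powers gives a zero-cycle of degree prime to $p$. The theorem on divisibility needs one more step.
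We prove it over the function fields of suitable $\nu_n$-varieties, and then descend by the degree formula.

We use the norm residue theorem, so we do not obtain a new proof of it. We do not remove the extensions of
degree prime to $p$, and we do not treat sums of three or more symbols. Nor do we settle the conjecture
(see \cite[Section 4]{Se}) that a class of degree $n$ split by a $\nu_{n-1}$-variety is a symbol.

The article is arranged as follows. Section \ref{Sym} fixes the terminology and contains two facts on $\nu_n$-varieties.
In Section \ref{Corr} we recall special correspondences and compute them on an orbit.
Section \ref{Lin} is pure algebra: it deals with the action of subgroups of $SL_n(\ff_p)$ on a polynomial ring.
In Section \ref{Tow} the operators of Section \ref{Lin} are realized by towers.
The main results are proven in Section \ref{Main}.

\section{Symbols and $\nu_n$-varieties}
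\label{Sym}

\subsection{Elementary moves}

All fields have characteristic zero. We fix a prime $p$ and $n\geq 2$, and write $\Ch=\op{CH}/p$.
Symbols are always taken in $K^M_*/p$. A field is {\it $p$-special} if the degrees of its finite extensions are
powers of $p$. Such a field contains $\mu_p$. Put $K={\mathbb Q}(\mu_p)$, and fix a primitive $p$-th root of unity in it.

A scheme over a field is {\it isotropic} if it has a closed point of degree prime to $p$. We will use two standard facts.
On a smooth isotropic variety, such a point can be found in any dense open subset. And if $X$ is smooth, connected and isotropic,
then any projective scheme which is isotropic over $F(X)$ is isotropic over $F$.
As in \cite{Vi25}, a smooth projective $X/F$ is a {\it norm variety} for $\alpha\in K^M_n(F)/p$ if, for every $L/F$,
$$
\alpha_L=0\quad\Longleftrightarrow\quad X_L\ \text{is isotropic}.
$$

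\begin{defi}
For $a\in F^{\times}$, let $N_a$ be the norm of the algebra $F_a=F[u]/(u^p-a)$. An {\it elementary move} on
$(a_1,\ldots,a_n)\in(F^{\times})^n$ replaces one entry $a_i$ by $a_i\cdot N_{a_l}(x)$, where $l\neq i$ and
$x\in F_{a_l}^{\times}$. A {\it chain} is a finite sequence of elementary moves.
\end{defi}

Elementary moves preserve the symbol, since $\{a,N_a(x)\}=0$. The inverse of an elementary move is an elementary
move, and so is the multiplication of an entry by a $p$-th power.

\subsection{The degree formula}

Let $\Omega_*$ be the Algebraic Cobordism of M.Levine and F.Morel \cite{LM}, and $\laz$ the Lazard ring. For a
projective scheme $Z$, the group $\Omega_d(Z)$ is generated by the classes $[V\row Z]$ with $V$ smooth, projective and connected of
dimension $d$, and the kernel of $\Omega_*(Z)\row\op{CH}_*(Z)$ is $\laz_{>0}\cdot\Omega_*(Z)$.

In this subsection $d=p^n-1$. The additive characteristic number $s_d:\laz_d\row\zz$ is divisible by $p$, and vanishes on products of
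elements of positive dimension. For $x\in\Omega_d(Z)$, we write $s_d(x)$ for its value on the image of $x$ in $\laz$.
A {\it $\nu_n$-variety} is a smooth projective connected variety $V$ of dimension $d$ with $s_d(V)\not\equiv 0\pmod{p^2}$.
The following is a form of Rost's degree formula \cite{Ro02} (for the relation with Symmetric operations see \cite[Section 7.2]{Vi16}).

\begin{lem}
\label{descent}
Let $V$ be a $\nu_n$-variety and $Z$ a projective scheme over $F$ with $\dim Z<p^n-1$. If $Z$ is isotropic over $F(V)$,
then it is isotropic over $F$.
\end{lem}

\begin{proof}
Let $T$ be projective and anisotropic, and let $x\in\Omega_d(T)$ vanish in $\op{CH}_d(T)$. Write $x=\sum u_ix_i$, with
$u_i\in\laz_{>0}$. Only the terms with $x_i\in\Omega_0(T)$ contribute to $s_d(x)$, and the degrees of these $x_i$ are divisible by $p$.
So $s_d(x)\equiv 0\pmod{p^2}$.

Suppose that $Z$ is anisotropic. Then $V$ is anisotropic as well. By resolution of singularities, there are a
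generically finite morphism $V'\row V$ of degree $e$ prime to $p$, with $V'$ smooth and projective, and a morphism $V'\row Z$. The observation above,
applied to $[V'\row V]-e\cdot[V\row V]$ and to $[V'\row Z]$, gives $e\cdot s_d(V)\equiv s_d(V')\equiv 0\pmod{p^2}$. This is a contradiction.
\end{proof}

\begin{lem}
\label{hyper}
Let $P$ be a smooth projective variety, $\cl$ a line bundle on it, and $Z$ the zero scheme of a section of $\cl^{\otimes p}$. Suppose that
$\deg(c_1(\cl)^{p^n}\cdot\xi)$ is prime to $p$, for some product $\xi$ of $\dim P-p^n$ first Chern classes. Then some $\nu_n$-variety admits a morphism to $Z$.
\end{lem}

\begin{proof}
Let $D$ and $\xi^{\Omega}$ be the same Chern classes taken in $\Omega^*$. The element
$x=c_1^{\Omega}(\cl^{\otimes p})\cdot\xi^{\Omega}=[p](D)\cdot\xi^{\Omega}\in\Omega_d(P)$ vanishes on $P\backslash Z$, so it comes from $\Omega_d(Z)$.
Let $u\in\laz_d$ be the coefficient at $D^{p^n}$ of the formal multiplication $[p](D)$. Then
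$$
s_d(x)=p\cdot s_d(D\xi^{\Omega})+s_d(u)\cdot\deg(c_1(\cl)^{p^n}\xi).
$$
The first term is divisible by $p^2$, and $s_d(u)=\pm(p-p^{p^n})$, as one sees from the logarithm of the universal formal group law.
Thus $s_d(x)\not\equiv 0\pmod{p^2}$. Hence one of the generators $[V\row Z]$ occurring in $x$ has $V$ a $\nu_n$-variety.
\end{proof}

\section{Special correspondences}
\label{Corr}

\subsection{General facts}

Let $H^{*,*}$ denote motivic cohomology with $\zz/p$-coefficients, over a field containing $K$, and let $\tau\in H^{0,1}$ be the class of our root of unity.
We use the Milnor operations $Q_i$ of V.Voevodsky \cite{Vo03}, of bidegree $(2p^i-1,p^i-1)$. We also use the norm residue theorem
\cite{Vo11} in the following form: the cone of $\tau:\zz/p(n-1)\row\zz/p(n)$ is ${\mathcal H}^n[-n]$, where ${\mathcal H}^n$ is the
sheaf associated with \'etale cohomology of degree $n$.

Let $Z\row B$ be a smooth surjective morphism of smooth schemes, and ${\mathcal Z}$ its \v{C}ech simplicial scheme.
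Let $\alpha\in H^{n,n}(B)$ vanish at the generic points of $Z$. In the exact sequence
$$
0\row H^{n,n-1}({\mathcal Z})\stackrel{\tau}{\longrightarrow}H^{n,n}({\mathcal Z})\row H^0({\mathcal Z},{\mathcal H}^n)
$$
the last group embeds into the cohomology of the generic points of $Z$. So there is a unique $\delta$ with $\tau\delta=\alpha|_{\mathcal Z}$.
For $0\leq r\leq n-1$, put
$$
w_r=\frac{p^n-1}{p-1}-p^r>0,\qquad
\mu_r=Q_0\cdots\widehat{Q_r}\cdots Q_{n-1}(\delta)\in H^{2w_r+1,w_r}({\mathcal Z}).
$$
The groups $H^{a,w}$ of a smooth scheme vanish for $a>2w$. So the spectral sequence of the simplicial scheme ${\mathcal Z}$ assigns to $\mu_r$ a class
$$
\rho_r\in\Ch^{w_r}(Z\times_BZ),\qquad\text{with}\qquad pr_{12}^*\rho_r+pr_{23}^*\rho_r=pr_{13}^*\rho_r,
$$
well defined up to {\it coboundaries} $pr_1^*z-pr_2^*z$. For $r=n-1$ this is the construction of \cite{Ro06}.
Since $\delta$ is unique, $\rho_r$ is compatible, up to coboundaries, with pull-backs in the pair $Z\row B$ and with extensions of the ground field.
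In particular, we get:

\begin{prop}
\label{cobound}
Let $b:\op{Spec}(L)\row B$ be a point with $b^*\alpha=0$. Then there is $z_r\in\Ch^{w_r}(Z_b)$ such that
$\rho_r|_{Z_b\times Z_b}=pr_1^*z_r-pr_2^*z_r$.
\end{prop}

\subsection{Case of a single orbit}
\label{orbit}

Fix $0\leq k\leq n-1$ and put $j=n-k$. Let $G=A\times A'$, where $A=\mu_p^n$ has basic characters $y_1,\ldots,y_n$, and
$A'=\mu_p^j$ has basic characters $\eta_{k+1},\ldots,\eta_n$. We approximate the classifying space of $\mu_p$ over $K$ by
$({\mathbb A}^{m+1}\backslash 0)/\mu_p$, with $m$ larger than all the weights which occur below. Taking products, we get a $G$-torsor
$E_A\times E_{A'}\row B=B_A\times B_{A'}$. Every $G$-torsor over a field containing $K$ is a fiber of this one.

For a $G$-variety $Y$, let $Y_B\row B$ be the associated bundle, so that $\Ch_G(Y)=\Ch(Y_B)$ in the relevant degrees.
We identify characters with their first Chern classes. Then
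$$
\Ch_A(pt)=R:=\ff_p[y_1,\ldots,y_n].
$$
Let $x_i,x_i'\in H^{1,1}(B)$ be the classes of the $\mu_p$-torsors given by $y_i$ and $\eta_i$, and put
\begin{equation}
\label{alpha}
\alpha=x_1\cdots x_k\cdot\Big(x_{k+1}\cdots x_n-(x_{k+1}+x'_{k+1})\cdots(x_n+x'_n)\Big).
\end{equation}

Let $Y$ be a smooth projective $G$-variety over $K$ such that $\alpha$ vanishes at the generic points of $Y_B$. We get classes
$\rho_r\in\Ch_G(Y\times Y)$. For $A$-fixed points $P,P'\in Y(\ov{K})$, denote by $\rho_r(P,P')\in R$ the restriction of $\rho_r$ to $(P,P')$.
We identify $A'$ with $\ff_p^j$.

\begin{prop}
\label{linear}
There are linear forms $\lambda_k,\ldots,\lambda_{n-1}$ on $A'$ with coefficients in $R$, whose determinant is non-zero, such that
$\rho_r(vP,P)=\lambda_r(v)$, for all $v\in A'$ and all points $P\in Y(\ov{K})$ with stabilizer $A$.
\end{prop}

\begin{proof}
We work over $\ov{K}$. Let $O$ be the orbit of $P$. Then $O_B=B_A\times E_{A'}$ is a Galois covering of $B$ with group $A'$. Its \v{C}ech
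scheme ${\mathcal O}$ projects to $B_A\times NA'$, where $NA'$ is the nerve of $A'$. This projection is an isomorphism on $H^{*,w}$ for $w\leq m$, since it is so termwise.
Coboundaries vanish here, because $A'$ acts trivially on $\Ch(O_B)=\Ch(B_A)$.

On ${\mathcal O}$ we have $x_i'=\tau e_i$, where the classes $e_i\in H^{1,0}$ come from the coordinates in $H^1(A',\ff_p)$. By the uniqueness of $\delta$,
$$
\delta|_{\mathcal O}=\sum_{i>k}\pm e_i\cdot x_1\cdots\widehat{x_i}\cdots x_n+(\text{terms containing a product of two $e$'s}).
$$
An element $v\in A'$ defines a loop $S^1\row NA'$. The restriction of $\mu_r$ to $B_A\times S^1$ is, up to sign, the suspension of $\rho_r(vP,P)$.
The restriction of $\delta$ is the suspension of $\sum_{i>k}\pm v_i\cdot x_1\cdots\widehat{x_i}\cdots x_n$.

The operations $Q_s$ are stable, and over $\ov{K}$ they are derivations with $Q_s(x_l)=\pm y_l^{p^s}$ and $Q_s(y_l)=0$ \cite{Vo03}.
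Consider the Moore matrix $(y_l^{p^s})$, where $0\leq s\leq n-1$ and $1\leq l\leq n$, and let $\Delta_{r,i}$ be its minor with $s=r$ and $l=i$ deleted.
We obtain
$$
\rho_r(vP,P)=\pm\sum_{i>k}\pm v_i\,\Delta_{r,i},
$$
where the outer sign depends on $r$ only, and the inner ones on $i$ only. By Jacobi's identity for complementary minors,
$$
\det(\Delta_{r,i})_{r\geq k,\,i>k}=\pm M(y_1,\ldots,y_n)^{j-1}\cdot M(y_1,\ldots,y_k)\neq 0.
$$
Here $M(u_1,\ldots,u_a)=\det(u_l^{p^s})_{0\leq s<a}$ is the Moore determinant.
\end{proof}

We will sum over the orbit with the help of the following identity (cf. D.Glynn \cite{Gl}).

\begin{lem}
\label{glynn}
Let $C_k,\ldots,C_{n-1}\in R$. The sum $\sum_{v\in A'}\prod_{r=k}^{n-1}(\lambda_r(v)+C_r)^{a_r}$ is zero if $\sum a_r<j(p-1)$, and is equal to
$(-1)^j\det(\lambda)^{p-1}$ if all $a_r=p-1$.
\end{lem}

\begin{proof}
For a polynomial in $v$ of degree at most $j(p-1)$, the sum over $\ff_p^j$ is $(-1)^j$ times the coefficient at $\prod v_i^{p-1}$. In characteristic $p$
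the ideal $(v_i^p)$ is $GL_j$-stable. The top component of the quotient by this ideal is spanned by $\prod v_i^{p-1}$, and $GL_j$ acts on it by
$\det^{p-1}$. So the coefficient of $\prod v_i^{p-1}$ in $\prod\lambda_r^{p-1}$ is $\det(\lambda)^{p-1}$.
\end{proof}

\section{Linear group action on a polynomial ring}
\label{Lin}

For $0\leq k\leq n-1$, let $G_k\subset SL_n(\ff_p)$ be the group of linear substitutions of $y_1,\ldots,y_n$ which fix $y_1,\ldots,y_k$.
Let $U_i$ be the group of substitutions which add to $y_i$ a linear combination of the other variables, and fix the latter.
Then $G_k$ is generated by the $U_i$ with $i>k$, and $G_{n-1}=U_n$.

For an $\ff_p$-space $S$ of linear forms, let $e_S(X)=\prod_{\chi\in S}(X-\chi)$. This polynomial is additive in $X$. The ring $R^{U_i}$ is generated by the
$y_l$, $l\neq i$, and by $e_S(y_i)$, where $S$ is the span of these $y_l$. So $R$ is free over $R^{U_i}$ with basis $y_i^a$, $0\leq a<p^{n-1}$. Denote by
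$$
\partial_i:R\row R^{U_i}\subset R
$$
the coefficient at $y_i^{p^{n-1}-1}$.

Now let $S$ be the span of $y_1,\ldots,y_k$, and put $j=n-k$, $q=p^k$ and $Y_i=e_S(y_i)$, for $i>k$. Write
$\prod(X-\chi)=\sum_{s=0}^jd_sX^{p^s}$, where $\chi$ runs over the span of $Y_{k+1},\ldots,Y_n$. Then $d_j=1$ and $d_0=\pm M(Y)^{p-1}$.
The invariants of the substitutions $y_i\mapsto y_i+S$, $i>k$, form the ring $\ff_p[y_1,\ldots,y_k,Y_{k+1},\ldots,Y_n]$. So, by Dickson's theorem \cite{Di},
$$
R^{G_k}=\ff_p[y_1,\ldots,y_k,M(Y),d_1,\ldots,d_{j-1}].
$$
Here $\deg M(Y)=q\frac{p^j-1}{p-1}$ and $\deg d_s=q(p^j-p^s)$. Hence $R$ is free over $R^{G_k}$. Let $I_k\subset R$ be the ideal generated by the
invariants of positive degree. Then $R/I_k$ is a complete intersection, so it is a Poincar\'e duality algebra. Its top degree is
$$
N_k=(j-1)p^n+p^k-j.
$$
For $k\leq n-2$, put
$$
\ell_k=N_k-N_{k+1}=p^n-1-(p-1)p^k.
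$$

\begin{lem}
\label{basis}
Let $k\leq n-2$, $H=G_{k+1}$ and $y=y_{k+1}$. Let $M'\in R^H$ be the Moore determinant in the above list of generators for $H$.
Then $R^H/(I_k\cap R^H)$ has the basis
$$
y^a\quad(0\leq a\leq\ell_k),\qquad y^aM'^{\,r}\quad(0\leq a<q,\ 1\leq r\leq p-2),
$$
its top degree is $\ell_k$, and $y^{\ell_k+1}\in I_k$.
\end{lem}

\begin{proof}
Since $R$ is free over $R^H$, the ideal $I_k\cap R^H$ is generated by the invariants of $G_k$ of positive degree.
Put $Y=Y_{k+1}$, and let $d_s'$ be the Dickson invariants for $H$. The additive polynomial for $G_k$ is obtained from the one for $H$ by the
substitution $X\mapsto X^p-Y^{p-1}X$. Thus
$$
M(Y_{k+1},\ldots,Y_n)=\pm YM',\qquad d_s=d'_{s-1}-Y^{(p-1)p^s}d'_s\quad(1\leq s\leq j-1).
$$
Modulo $y_1,\ldots,y_k$ we have $Y=y^q$. The relations $d_s=0$ eliminate $d_1',\ldots,d'_{j-2}$, and leave $d_0'=Y^{p^j-p}$. So our ring is
$$
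\ff_p[y,M']\big/\big(y^qM',\ M'^{\,p-1}\pm y^{q(p^j-p)}\big).
$$
It has dimension $q(p^j-1)$ and top degree $q(p^j-p+1)-1=\ell_k$. The listed monomials span it, and there are $q(p^j-1)$ of them.
\end{proof}

A {\it word of level $k$} is a composition of operators $\partial_i$, $i>k$, and of multiplications by monomials. It is a homogeneous $R^{G_k}$-linear
endomorphism of $R$. The next result is the key to the whole construction.

\begin{thm}
\label{words}
For each $k\leq n-2$ there is a word $\theta_k$ of level $k$ and degree $-\ell_k$ with $\theta_k(y_{k+1}^{\ell_k})\neq 0$. For each $k\leq n-1$, the word
$$
D_k=\theta_k\circ\theta_{k+1}\circ\ldots\circ\theta_{n-2}\circ\partial_n
$$
of degree $-N_k$ is non-zero.
\end{thm}

\begin{proof}
We use descending induction on $k$. The case $k=n-1$ is clear. Let $k\leq n-2$, and keep the notation of Lemma \ref{basis}.

By degree, $D_{k+1}$ kills all elements of a homogeneous basis of $R$ over $R^H$ except the top one, $b$, and sends $b$ to a non-zero constant.
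By Poincar\'e duality, the pairing $D_{k+1}(fh)$ on $R$ is perfect over $R^H$. Hence every $R^H$-linear endomorphism of $R$ is a linear combination of words
of level $k$. The same holds for $R^{U_i}$-linear endomorphisms, $i>k$.

Words act on $C=R/I_k$. Let $J\subset C$ consist of the elements which every word of level $k$ sends to an element with zero constant term. This is
the largest proper homogeneous ideal stable under all $\partial_i$, $i>k$. It is enough to prove that $J=0$. Indeed, then $y^{\ell_k}\notin J$ by
Lemma \ref{basis}, which gives $\theta_k$, and $D_k(y^{\ell_k}b)\neq 0$.

Suppose that $J\neq 0$, and let $f\in J$ be a non-zero homogeneous element of minimal degree $a>0$. Let $\Gamma$ be either $H$ or one of the $U_i$, $i>k$.
Expand $f$ in a homogeneous basis of $R$ over $R^{\Gamma}$ containing $1$. All the coefficients lie in $J$, and those at the basis elements
of positive degree vanish in $C$, by minimality. So $f$ lies in the image of $R^{\Gamma}$. This has three consequences.
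\begin{itemize}
\item[$(i)$] $f$ is $G_k$-invariant in $C$.
\item[$(ii)$] $f$ comes from $R^H$. So $a\leq\ell_k$ and $y^{\ell_k-a+1}f=0$.
\item[$(iii)$] $\partial_i(fh)=f\partial_i(h)$ in $C$, for $i>k$. So the annihilator of $f$ is stable under these $\partial_i$, and is contained in $J$.
\end{itemize}
Thus $y^{\ell_k-a+1}$ is a non-zero element of $J$, and $\ell_k-a+1\geq a$. Therefore
$$
a\leq\frac{q(p^j-p+1)}{2}<q(p^j-p^{j-1})=\min_{1\leq s\leq j-1}\deg d_s.
$$
So, in degree $a$, the ring $C$ coincides with $\ff_p[y_{k+1},\ldots,y_n]/(M^q)$, where $M=M(y_{k+1},\ldots,y_n)$. Recall that $M$ is, up to a scalar, the product of all the linear forms in
these variables, one from each line. In this ring $M'=\pm(M/y)^q$. Since $\deg M'>q$, Lemma \ref{basis} gives
$$
f=\beta y^a+\beta' y^{a_0}M'^{\,r},\qquad 0\leq a_0<q,\quad 1\leq r\leq p-2,
$$
where the second term may be absent. Put $c=y_{k+2}$.

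The polynomial $M$ vanishes on $\ff_p^j$. So $f$ defines a function on $\ff_p^j$, which by $(i)$ is constant on the non-zero vectors.
Its value at the first basis vector is $\beta$. Suppose that $\beta\neq 0$. Then $(p-1)\mid a$, by homogeneity. Also, the second term does not vanish at the
second basis vector. This forces $a_0=0$ and $j=2$, because for $j>2$ the form $y_{k+3}$ divides $M'$. But then $a=rpq$ is not divisible by $p-1$. Hence $\beta=0$.

So $f=\beta'y^{a_0}M'^{\,r}$, with $\beta'\neq 0$. This polynomial is divisible by $c^q$, but not by $y^q$. The substitution $y\mapsto c$, $c\mapsto-y$ transforms it into
a polynomial divisible by $y^q$. Since $y^q$ divides $M^q$, this contradicts $(i)$. Thus $J=0$.
\end{proof}

\begin{cor}
\label{coeff}
Suppose that $D_k=\sum_{g\in G_k}\phi(g)\cdot g$, with $\phi(g)$ in the field of fractions of $R$. Then $\phi(1)\neq 0$.
\end{cor}

\begin{proof}
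An $R^{G_k}$-linear operator of degree $-N_k$ is determined by its restriction to the one-dimensional top component of $R/I_k$. The group $G_k$ acts trivially on
this component, as it is generated by elements of order $p$. So $D_k\circ g=D_k$, for all $g\in G_k$. By the linear independence of
automorphisms, $\phi$ is constant. It is non-zero, since $D_k\neq 0$.
\end{proof}

\section{Towers of Kummer algebras}
\label{Tow}

Following Rost, by a {\it form} on a scheme $Z$ we mean a line bundle $L$ together with a section $\ffi$ of $L^{\otimes p}$. At a point where it does not vanish,
a form gives a non-zero element of the residue field, well defined up to $p$-th powers. Forms can be multiplied.

A form $(L,\psi)$ defines the Kummer algebra $\bigoplus_{r=0}^{p-1}L^{-r}$. Let $\pp(\psi)\row Z$ be the bundle of lines in this algebra.
The norm of the algebra is a form $(\co(1),N_{\psi})$ on $\pp(\psi)$. The class $h=c_1(\co(1))$ satisfies in $\Ch(\pp(\psi))$ the relation
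\begin{equation}
\label{rel}
0=\prod_{r=0}^{p-1}\big(h-r\cdot c_1(L)\big)=h^p-c_1(L)^{p-1}h.
\end{equation}

For an $n$-tuple of forms $(L_i,\ffi_i)$ and $f\in R$, we write $f(L)$ for the value of $f$ on the classes $c_1(L_i)$.

\begin{prop}
\label{tower}
Let $w$ be a word of level $k$. To each $n$-tuple of forms $(L_i,\ffi_i)$ on a smooth scheme $Z$ one can assign a tower $\pi:S\row Z$ of bundles of the type
$\pp(\psi)$, an $n$-tuple of forms $(L_i',\ffi_i')$ on $S$, and a product $\xi$ of first Chern classes on $S$. The assignment is compatible with pull-backs and
with group actions, does not change the first $k$ forms, and has the following properties.
\begin{itemize}
\item[$(1)$] $f(L')=\pi^*f(L)$, for $f\in R^{G_k}$. There is $c\in\ff_p^{\times}$ such that $\pi_*(\xi\cdot f(L'))=c\cdot(wf)(L)$, for all $f\in R$.
The relative dimension of $\pi$ is $\op{codim}\xi-\deg w$.
\item[$(2)$] Let $x$ be a point of $S$ at which the $\ffi_i$ do not vanish. Call $x$ {\rm regular} if none of the forms occurring in the construction vanishes at $x$.
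If $x$ is regular, the tuples $\ffi(x)$ and $\ffi'(x)$ are connected by a chain, of length bounded in terms of $w$. Otherwise, the symbol
$\{\ffi_1(x),\ldots,\ffi_n(x)\}$ is zero.
\item[$(3)$] Let a power of $\mu_p$ act on $Z$ and on the forms. Let $z$ be a geometric fixed point at which the $\ffi_i$ do not vanish, and at which the characters $u_i$ of the $L_i$ are
linearly independent. Then there are finitely many fixed points $P$ over $z$. They are regular, and for each of them there is $g_P\in G_k$ such that
the character of $L_i'$ at $P$ is $(g_Py_i)(u_1,\ldots,u_n)$.
\end{itemize}
\end{prop}

\begin{proof}
For the multiplication by a monomial $f$, take $S=Z$ and $\xi=f(L)$. For a composition $w_1\circ w_2$, first apply the construction for $w_1$, then apply the construction
for $w_2$ to the resulting forms, and multiply the two classes $\xi$. The properties are inherited (use the projection formula). So it is enough to treat
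$w=\partial_i$, with $G_k$ replaced by $U_i$. We do it by induction on $n$.

Consider the $n-1$ forms $\ffi_l$, $l\neq i$. If $n>2$, apply to them the construction for the word $\theta_0$ in $n-1$ variables. We get $S_0\row Z$, a class $\xi$,
and $n-1$ auxiliary forms. Let $\psi$ be the first of these, and $\hat{y}$ the first Chern class of its line bundle. If $n=2$, put $S_0=Z$ and $\xi=1$, and
let $\psi$ be the only form with $l\neq i$. In both cases $\xi\cdot\hat{y}^{p^{n-1}-p}$ pushes forward to a non-zero constant on $Z$. Put
$$
S=\pp(\psi)\row S_0,\qquad\ffi_i'=\ffi_i\cdot N_{\psi},\qquad\ffi_l'=\ffi_l\quad(l\neq i).
$$

(1) We have $c_1(L_i')=c_1(L_i)+h$. Let $e(X)$ be the additive polynomial of the span of the $y_l$, $l\neq i$. Its coefficients are $SL_{n-1}$-invariant. By induction, they take the
same values on the forms $\ffi_l$ and on the auxiliary forms. So $e(X)$ becomes divisible by $X^p-\hat{y}^{p-1}X$ on $S_0$, and $e(h)=0$ by (\ref{rel}).
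This proves the first claim for the generators of $R^{U_i}$.

The map $\pi_*(\xi\cdot-)$ lowers the codimension by $p^{n-1}-1$. So it kills $c_1(L_i')^a$ and $h^a$, for $a<p^{n-1}-1$. For $a=p^{n-1}-1$ it takes the same value on these two classes.
By (\ref{rel}), $h^{p^{n-1}-1}=\hat{y}^{p^{n-1}-p}h^{p-1}$, so this value is a non-zero constant. This proves (1).

(2) At a regular point, perform on the entries $l\neq i$ the chain which leads to the auxiliary forms. Then multiply the $i$-th entry by $N_{\psi}$, and undo the first chain.
Corrections by $p$-th powers are elementary moves too. Let $x$ be not regular. If its image in $S_0$ is not regular, we use induction. If that image is regular, then $N_{\psi}$ vanishes at a non-zero element
of the Kummer algebra. So $\psi(x)$ is a $p$-th power, and the symbol is zero.

(3) By induction, the fixed points of $S_0$ over $z$ are regular and finite in number. At each of them the character $\chi$ of $\psi$ is a non-zero combination of the $u_l$, $l\neq i$.
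So the lines $L^{-r}$ in the Kummer algebra have distinct characters, and they are the only fixed points in the fiber. The norm of such a line is $\pm\psi^r\neq 0$, and the character
of $L_i'$ there is $u_i+r\chi$.
\end{proof}

\section{The chain lemma for all primes}
\label{Main}

\subsection{Construction}

We return to the group $G=A\times A'$ of Subsection \ref{orbit}. The characters $y_1,\ldots,y_n$ give $n$ equivariant nowhere vanishing forms on the point. Apply to them Proposition
\ref{tower}, for the word $D_k$. We get a smooth projective $A$-variety $S$ with forms $(L_i',\ffi_i')$ and a class $\xi$, where $\dim S=\op{codim}\xi+N_k$.
Let $A'$ act trivially on these data. Let $\chi_i=y_i+\eta_i$, and consider the finite $G$-equivariant covering
$$
W=\{\,w_i\in L_i'\otimes\chi_i^{-1}\ |\ w_i^p=\ffi_i',\ \ k<i\leq n\,\}\longrightarrow S.
$$
Over the regular locus of $S$ it is an $A'$-torsor $W^{\circ}$. Let $Y$ be an equivariant resolution of singularities of the closure of $W^{\circ}$ which is an isomorphism over $W^{\circ}$.

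Let $F\supset K$, and let $a_1,\ldots,a_n,b_{k+1},\ldots,b_n\in F^{\times}$. Choose a point of $B(F)$ at which the forms given by the characters $y_i$ and $\chi_i$ take the values $a_i$ and $b_i$, up to $p$-th powers.
Denote by $Y_{a,b}$ the fiber of $Y_B$ at this point. The class (\ref{alpha}) restricts, up to sign, to
$$
\alpha_{a,b}=\{a_1,\ldots,a_n\}-\{a_1,\ldots,a_k,b_{k+1},\ldots,b_n\}.
$$
At a point of $Y_{a,b}$ lying in the twisted form of $W^{\circ}$, the value of $\ffi_i'$ is $b_i$ times a $p$-th power, for $i>k$. By Proposition \ref{tower}(2), such a point gives a chain between the two tuples.
In particular, $\alpha$ vanishes at the generic points of $Y_B$. So we have the classes $\rho_r\in\Ch_G(Y\times Y)$.

\begin{prop}
\label{number}
The $A$-fixed points of $Y$ over $\ov{K}$ are isolated, and there is at least one, $P_0$. Let $Z_r\in\Ch_A(Y_{\ov{K}})$ be the restriction of $\rho_r$ to $Y\times P_0$.
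\begin{itemize}
\item[$(1)$] $\deg\big(\xi\cdot\prod_{r=k}^{n-1}Z_r^{p-1}\big)\neq 0$ in $\ff_p$.
\item[$(2)$] If $\gamma\in\Ch_G(Y)$ and $\sum a_r<j(p-1)$, then $\deg\big(\gamma\cdot\prod_{r=k}^{n-1}Z_r^{a_r}\big)=0$.
\end{itemize}
\end{prop}

\begin{proof}
We use the localization formula for $A$: on a smooth projective variety with isolated fixed points, the push-forward to $R$ of an equivariant class $\gamma$ is
$\sum_P\gamma(P)/e_P$, where $e_P$ is the product of the tangent weights. It can be checked in the equivariant singular cohomology of complex points with
$\ff_p$-coefficients, since $R$ embeds into the cohomology of the classifying space.

Apply it first to $S$. By Proposition \ref{tower}(1) and (3),
$$
c\cdot D_k=\sum_{P\in S^A}\frac{\xi(P)}{e_P}\,g_P.
$$
Hence, by Corollary \ref{coeff},
$$
\phi:=\sum_{P\in S^A,\ g_P=1}\frac{\xi(P)}{e_P}\neq 0.
$$

An $A$-fixed point of $Y$ lies over some $P\in S^A$. Such a $P$ is regular, so the fiber over it is a free $A'$-orbit in $W^{\circ}$. The group $A$ acts on the non-zero coordinate $w_i$
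by the character $g_Py_i-y_i$. So the fiber is fixed pointwise if $g_P=1$, and contains no fixed points otherwise. Since $W^{\circ}\row S$ is \'etale, the tangent weights
at the points of the fiber are those at $P$. This proves the first sentence.

Choose a point $\tilde{P}$ in each fixed fiber. By the cocycle condition and Proposition \ref{linear},
$$
Z_r(v\tilde{P})=\lambda_r(v)+\rho_r(\tilde{P},P_0),\qquad v\in A'.
$$
On the other hand, a $G$-equivariant class takes the same value at all points of an $A'$-orbit. Now (2) follows from the localization formula on $Y$ and Lemma \ref{glynn}.
In the same way, the equivariant push-forward of $\xi\prod Z_r^{p-1}$ is
$$
(-1)^j\det(\lambda)^{p-1}\cdot\phi\neq 0.
$$
Finally, $(p-1)\sum_{r=k}^{n-1}w_r=j(p^n-1)-(p^n-p^k)=N_k$. So this push-forward has degree zero, and it is the number in (1).
\end{proof}

\begin{thm}
\label{cycle}
Let $L/F$ be an extension over which $\alpha_{a,b}$ vanishes. Then there is $z\in\Ch^{N_k}((Y_{a,b})_L)$ which over $\ov{L}$ becomes the non-equivariant image of
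$\prod_{r=k}^{n-1}Z_r^{p-1}$. In particular, $\deg(\xi\cdot z)\neq 0$ in $\ff_p$.
\end{thm}

\begin{proof}
By Proposition \ref{cobound}, over $L$ we have $\rho_r=pr_1^*z_r-pr_2^*z_r$. Over $\ov{L}$ the variety $Y_{a,b}$ becomes isomorphic to $Y$. Restrict the equality to $Y\times P_0$.
Since $w_r>0$, the class $z_r$ restricts to zero on $P_0$. So $z_r$ becomes the image of $Z_r$. Take $z=\prod z_r^{p-1}$ and apply Proposition \ref{number}(1).
\end{proof}

\begin{thm}
\label{chain}
There is a number $N$, depending only on $n$ and $p$, with the following property. Let $F$ be a $p$-special field of characteristic zero.
Then $\{a_1,\ldots,a_n\}=\{b_1,\ldots,b_n\}$ in $K^M_n(F)/p$ if and only if $(a_1,\ldots,a_n)$ and $(b_1,\ldots,b_n)$ are connected by at most $N$ elementary moves.
\end{thm}

\begin{proof}
Take $k=0$. If the symbols are equal, then the smooth variety $Y_{a,b}$ is isotropic, by Theorem \ref{cycle}. So the twisted form of $W^{\circ}$, which is dense and open in it, has a closed point of
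degree prime to $p$. As $F$ is $p$-special, this is an $F$-point. It gives a chain whose length is bounded in terms of the word $D_0$. The converse is clear.
\end{proof}

\begin{thm}
\label{norm}
Let $F$ be a field of characteristic zero. A sum of two symbols in $K^M_n(F)/p$ which have $k$ common slots, $0\leq k\leq n-1$, has a norm variety of dimension
$$
N_k=(n-k-1)p^n+p^k-(n-k).
$$
In particular, every sum of two symbols has a norm variety of dimension $(n-1)(p^n-1)$.
\end{thm}

\begin{proof}
A norm variety over $F(\mu_p)$, considered as a scheme over $F$, is a norm variety over $F$. So we may assume that $F\supset K$ and that our class is $\alpha_{a,b}$.
Modulo $p$, the first Chern class of any line bundle is that of a very ample one. So $\xi$ is represented on $Y_{a,b}$ by a smooth complete intersection of dimension $N_k$.
By Proposition \ref{number}(1), the class $\prod Z_r^{p-1}$ has non-zero degree on one of its connected components $X$.

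If $\alpha_{a,b}$ vanishes over $L$, then $X_L$ is isotropic, by Theorem \ref{cycle}. Conversely, $\alpha_{a,b}$ vanishes at the generic points of the smooth variety $Y_{a,b}$, and
hence at all its points. So, if $X_L$ is isotropic, then $\alpha_{a,b}$ vanishes over $L$, by the transfer argument.
\end{proof}

\subsection{Some consequences}

First we show that symbols can be linked at the price of passing to the function field of a $\nu_n$-variety.

\begin{prop}
\label{link}
Let $\sigma=\{t_1,\ldots,t_m,a_{m+1},\ldots,a_n\}$ and $\sigma'=\{t_1,\ldots,t_m,a'_{m+1},\ldots,a'_n\}$ be symbols over $F\supset K$, where $m\leq n-2$.
Then there is a $\nu_n$-variety $V$ such that, over $F(V)$, either one of the two symbols is zero, or they have presentations beginning with the same $m+1$ entries
$t_1,\ldots,t_m,t$.
\end{prop}

\begin{proof}
Apply Proposition \ref{tower} for the word $\theta_m$ to the two tuples, considered as forms on $\op{Spec}(F)$. We get varieties $S$, $S'$ with classes $\xi$, $\xi'$. Let $(L,\ffi)$ and $(L',\ffi')$ be the resulting
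forms number $m+1$, and $y$, $y'$ the first Chern classes of $L$, $L'$. Put $\ell=\ell_m$. By Theorem \ref{words}, Lemma \ref{basis} and Proposition \ref{tower}(1),
$$
\deg(\xi y^{\ell})\neq 0,\qquad y^{\ell+1}=0,
$$
and the same holds for $y'$.

Let $P\row S\times S'$ be the bundle of lines in $L^{-1}\oplus L'^{-1}$. It carries tautological sections $u$ of $L^{-1}(1)$ and $u'$ of $L'^{-1}(1)$, which have no common zeros.
Let $Z\subset P$ be the zero scheme of the section $\ffi u^p-\ffi'u'^p$ of $\co(p)$. The class $D=c_1(\co(1))$ satisfies $(D-y)(D-y')=0$. So $D^{p^n}$ pushes forward to
$\sum_{e+e'=p^n-1}y^ey'^{e'}$ on $S\times S'$.

Since $m\leq n-2$, we have $2(p-1)p^m\leq p^n-1$, that is, $2\ell\geq p^n-1$. Choose $e,e'\leq\ell$ with $e+e'=p^n-1$. Then
$$
\deg\big(D^{p^n}\cdot\xi\,\xi'\,y^{\ell-e}y'^{\ell-e'}\big)=\deg(\xi y^{\ell})\cdot\deg(\xi'y'^{\ell})\neq 0,
$$
since in each of the other terms one of the exponents exceeds $\ell$. By Lemma \ref{hyper}, some $\nu_n$-variety $V$ maps to $Z$. This gives $F(V)$-points of $S$ and of $S'$.
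If one of them is not regular, then the respective symbol vanishes. If both are regular, then $u$ and $u'$ are both non-zero, and $\ffi/\ffi'$ is a $p$-th power. It remains to apply Proposition \ref{tower}(2).
\end{proof}

\begin{thm}
\label{factor}
Let $F$ be a $p$-special field of characteristic zero, and $1\leq k<n$. Suppose that a symbol $\sigma\in K^M_n(F)/p$ is divisible by $\{t_1,\ldots,t_k\}$ in $K^M_*(F)/p$. Then
$$
\sigma=\{t_1,\ldots,t_k,c_{k+1},\ldots,c_n\},\qquad\text{for some}\quad c_{k+1},\ldots,c_n\in F^{\times}.
$$
\end{thm}

\begin{proof}
By induction, we may assume that $\sigma=\{t_1,\ldots,t_m,a_{m+1},\ldots,a_n\}$, where $m=k-1\leq n-2$. Call a class over $L/F$ {\it good} if it is a symbol with a presentation
beginning with $t_1,\ldots,t_k$. The zero class is good.

Let $S_1$ and $\xi_1$ be the tower and the class assigned to our tuple and to the word $\theta_m$, and let $\ffi$ be the resulting form number $k$. Let $W_1\row S_1$ be the finite covering $\ffi=t_kw^p$.
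Represent $\xi_1$ by a complete intersection $T\subset S_1$ of very ample divisors, and let $Z\subset W_1$ be the preimage of $T$. Then
$$
\dim Z=\ell_m<p^n-1.
$$

If $Z(L)\neq\emptyset$, then $\sigma_L$ is good. This follows from Proposition \ref{tower}(2), whether the point is regular or not.

Conversely, if $\sigma_L$ is good, then $Z_L$ is isotropic. Indeed, let $\sigma_L=\{t_1,\ldots,t_m,b_{m+1},\ldots,b_n\}$, with $b_{m+1}=t_k$. Apply Theorem \ref{cycle} over $L$, with $m$ common slots.
Since $D_m=\theta_m\circ D_{m+1}$, the tower for $D_m$ is built over $S_1$. Its further steps do not change the form number $k$, and its class is $\xi_1\xi_2$, for some $\xi_2$.
So the variety $Y_{a,b}$ maps to $(W_1)_L$. The push-forward of $\xi_1\cdot\xi_2z$ has degree prime to $p$. It is represented by a zero-cycle on $Z_L$, because it is obtained by intersecting with the
divisors which define $T$.

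By assumption, $\sigma$ is a sum of good symbols. Take two of them, and apply Proposition \ref{link} repeatedly. After at most $n-1-k$ steps, either one of the two vanishes, or they have $n-1$ common slots beginning with
$t_1,\ldots,t_k$. In both cases their sum is good. Continuing in this way, we get a finite tower of fields $F=F_0\subset F_1\subset\ldots\subset F_s$, in which each field is the function field of a
$\nu_n$-variety over the previous one, and $\sigma$ is good over $F_s$. So $Z$ is isotropic over $F_s$. By Lemma \ref{descent}, it is isotropic over $F$. As $F$ is $p$-special,
$Z(F)\neq\emptyset$, and $\sigma$ is good.
\end{proof}

By \cite[Theorem 2.1]{MS}, a class which vanishes over all splitting fields of a symbol is divisible by this symbol. So we get the analogue of the theorem on Pfister forms which become
hyperbolic over the function field of a Pfister quadric.

\begin{cor}
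Let $F$ be a $p$-special field of characteristic zero, and let $s$ and $\sigma$ be symbols over $F$ with $0<\deg s<\deg\sigma$. Then $\sigma$ vanishes over every
field over which $s$ vanishes if and only if $\sigma=s\cdot s'$, for some symbol $s'$.
\end{cor}

Finally, the dimension in Theorem \ref{norm} cannot be lowered.

\begin{thm}
\label{cdim}
Let $a_1,\ldots,a_n,b_{k+1},\ldots,b_n$ be independent variables over $K$. Then every norm variety for $\alpha_{a,b}$ has dimension at least $N_k$.
\end{thm}

\begin{proof}
A norm variety stays such under field extensions. So we may work over $F=K(B)$, with $Y_{a,b}$ the generic fiber of $Y_B$. Every class in $\Ch(Y_{a,b})$ then comes from $\Ch_G(Y)$.
Let $\ov{Z}_r$ be the image of $Z_r$ in $\Ch(Y_{\ov{F}})$. Choose a connected component $Y_0$ of $Y_{a,b}$ on which $\xi\prod\ov{Z}_r^{\,p-1}$ has non-zero degree.

Suppose that $X$ is a norm variety of dimension less than $N_k$. Over the function field of each component of $X$, the variety $Y_{a,b}$ has a point of degree prime to $p$. Let $Y'\subset Y_{a,b}$ be the
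union of the closures of the images of these points. Then $\dim Y'<N_k$, and $Y'$ is isotropic whenever $X$ is. In particular, it is isotropic over $F(Y_0)$.
So there are a smooth projective $Y''$, a generically finite $f:Y''\row Y_0$ of degree prime to $p$, and a morphism $g:Y''\row Y_{a,b}$ which factors through a smooth variety of dimension less than $N_k$.

The class $\gamma_r=(f,g)^*\rho_r$ is defined over $F$. By the cocycle condition, it is equal to $f^*\ov{Z}_r-g^*\ov{Z}_r$ over $\ov{F}$. By dimension,
$$
\prod_{r=k}^{n-1}(f^*\ov{Z}_r-\gamma_r)^{p-1}=g^*\prod_{r=k}^{n-1}\ov{Z}_r^{\,p-1}=0.
$$
Multiply by $f^*\xi$, expand, and push forward along $f$. The term without the $\gamma_r$ has non-zero degree. Each of the other terms has the form $\gamma\cdot\prod\ov{Z}_r^{\,a_r}$, where $\gamma$ is defined over $F$ and
$\sum a_r<j(p-1)$. It has degree zero, by Proposition \ref{number}(2). This is a contradiction.
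\end{proof}

\begin{rem}
For $n=2$ and $k=0$ we get $p^2-1$, the dimension of the Severi--Brauer variety of a product of two algebras of degree $p$. For $k=n-1$ we get the dimension $p^{n-1}-1$ of Rost's norm variety.
For $p=2$, the number $N_k$ agrees with the canonical $2$-dimension of the maximal orthogonal Grassmannian of an anisotropic form of dimension $2^{n+1}-2^{k+1}$ in $I^n$, computed by
A.Lavrenov, P.Sechin and M.Zhykhovich \cite[Corollary 1.2]{LSZ}.
\end{rem}

\end{document}
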